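\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\bbR{\mathbb{R}}
\def\bbZ{\mathbb{Z}}
\def\bfp{\mathbf{p}}
\def\bfq{\mathbf{q}}
\def\calG{\mathcal{G}}
\def\calM{\mathcal{M}}
\def\calO{\mathcal{O}}
\def\calR{\mathcal{R}}
\def\calX{\mathcal{X}}

\begin{document}

\title[Fundamental relations in cluster groupoids]
{Undecidability of the fundamental relations in cluster groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nakanishi asked for a description of the fundamental relations of a cluster
groupoid in terms of its exchange matrices. We show that no effective
description exists in general. Already for skew-symmetric matrices of one fixed
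size, no algorithm decides whether the relations of rank two present the
groupoid, and the same holds for every other bound on the rank. In the positive
direction, we prove that the commutation relations present the groupoid exactly
when no pentagon, hexagon, or octagon occurs. The main step is an analogue of
the Adian--Rabin theorem for quivers. It also shows that one cannot decide
whether mutations can produce exactly $k$ arrows between two vertices, which
answers a question of Fomin.
\end{abstract}

\maketitle

\section{Introduction: Presentation problem}
\label{sec:intro}

Take a skew-symmetrizable integer matrix $B=(b_{ij})_{i,j=1}^n$, and mutate it
repeatedly by the rule
\begin{align}
\label{eq:mut}
b'_{ij}=
\begin{cases}
-b_{ij} & \text{$i=k$ or $j=k$},\\
b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+ & i,j\neq k,
\end{cases}
\end{align}
where $[a]_+=\max(a,0)$. At the same time, mutate a cluster attached to $B$.
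A sequence of mutations is a \emph{period} if it brings back the initial cluster
up to a permutation. The synchronicity theorems collected in \cite{Nak21} show
that the periods depend on $B$ alone, and that $x$-variables, universal
$y$-variables, $C$-matrices and $G$-matrices all have the same ones. They are
the relations of a single groupoid, the \emph{cluster groupoid} $\calG(B)$
\cite{FG09}. Equivalently, they are the closed walks in the exchange graph
$\Gamma(B)$.

The basic periods involve two directions. When $|b_{ij}b_{ji}|$ is $0$, $1$, $2$,
or $3$, alternating mutations at $i$ and $j$ close up after $4$, $5$, $6$, or $8$
steps \cite{FZ02}. We call the period of length $4$ a \emph{square}. These four
periods resemble the braid relations of a Coxeter group, and this analogy led to
the following problem.

\begin{problem}[{\cite[Problem 6.1]{Nak21}}]
\label{prob:main}
Determine, from the exchange matrices, a set of fundamental relations for
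$\calG(B)$.
\end{problem}

Let us say that a family of periods \emph{suffices} if it generates all relations,
and that a period has \emph{rank at most $r$} if it uses at most $r$ directions.
Fomin and Zelevinsky suggested in \cite{FZ02} that rank two always suffices. This
is true in finite type \cite{FZ03} and for most surfaces, but it fails for closed
surfaces with two punctures \cite[Remark 9.19]{FST08}. Warkentin \cite{War14} and
Kim and Yamazaki \cite{KY20} conjectured it for acyclic type; see \cite{KY20} for
a survey. The least one would ask of a solution of Problem \ref{prob:main} is that
it tell, for a given $B$, whether anything beyond rank two is needed. Our main
result is that this cannot be done.

\begin{thm}[Undecidability]
\label{thm:main}
For every $r\geq 2$ there is an integer $n$ with the following property. No
algorithm decides, for a given $n\times n$ skew-symmetric integer matrix $B$,
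whether the periods of rank at most $r$ suffice for $\calG(B)$. This remains true
under the promise that either the squares suffice, or the periods of rank at most
$r$ do not.
\end{thm}

One half of the promise comes from a complete solution of Problem \ref{prob:main}
for a large class of matrices. The class includes all matrices with even entries.

\begin{thm}[Commutation relations]
\label{thm:squares}
Let $B$ be skew-symmetrizable. The squares suffice for $\calG(B)$ if and only if
no matrix mutation equivalent to $B$ has indices $i,j$ with
$1\leq |b_{ij}b_{ji}|\leq 3$.
\end{thm}

For quivers in which any two vertices are joined by at least two arrows, the
absence of cycles in the exchange graph was studied in \cite{War14,FN23}.
Theorem \ref{thm:squares} allows zero entries, which are essential in our
construction.

We derive Theorem \ref{thm:main} from the following statement about quivers. It
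plays the role that the Adian--Rabin theorem \cite[Chapter IV]{LS77} plays for
finitely presented groups.

\begin{thm}[Dichotomy]
\label{thm:dichotomy}
Fix a quiver $Q_0$, an integer $\theta\geq4$, and a finitely presented group $G$.
There are an integer $n$ and an algorithm which assigns an $n$-vertex quiver $Q(w)$
to each word $w$ in the generators of $G$, such that the following hold.
\par
(1). If $w=1$ in $G$, then $Q_0$ is a full subquiver of some quiver mutation
equivalent to $Q(w)$.
\par
(2). If $w\neq1$ in $G$, then in every quiver mutation equivalent to $Q(w)$, any two
adjacent vertices are joined by at least $\theta$ arrows.
\par
\noindent
Moreover, only the arrows at one vertex of $Q(w)$ depend on $w$.
\end{thm}

Fomin asked for an algorithm that decides whether a quiver can be mutated so that
some two vertices are joined by exactly $k$ arrows. Soukup \cite{Sou25} records this
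question and proves NP-hardness results for it. Theorem \ref{thm:dichotomy} shows
that there is no such algorithm for any $k\geq1$ (Corollary \ref{cor:fomin}).

The difficulty in Theorem \ref{thm:dichotomy} lies in (2), which concerns all
mutation sequences. Our quivers contain blocks of eight pairwise nonadjacent
vertices. Mutating a whole block performs one step of a linear computation, and we
must show that nothing else can lead to a small number of arrows. The tool for this
is a combination theorem (Theorem \ref{thm:sandwich}), in which the pieces being
combined are arbitrary. It extends the forks of Warkentin \cite{War14}; for other
developments of that idea see \cite{Erv23,FN23,BN26}. The blocks were suggested by
the realizations of Weyl groups by mutations in \cite{GS18,IIO21}. The linear
computation rests on Mihailova's subgroup \cite{Mih58}.

Part \ref{part:one} (Sections \ref{sec:cluster}--\ref{sec:forks}) treats the
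relations of cluster groupoids and develops the criteria needed for (2).
Part \ref{part:two} (Sections \ref{sec:linear}--\ref{sec:open}) constructs $Q(w)$,
proves Theorems \ref{thm:dichotomy} and \ref{thm:main}, and discusses what remains of
Problem \ref{prob:main}.

\part{Relations and thick quivers}
\label{part:one}

\section{Cluster patterns and their relations}
\label{sec:cluster}

We use the terminology of \cite{FZ07,Nak21}. A skew-symmetric matrix is identified
with the quiver that has $[b_{ij}]_+$ arrows $i\to j$. For a set $I$ of indices,
$B|_I$ is the principal submatrix, or full subquiver, on $I$. Restriction to $I$
commutes with mutations in $I$.

The vertices of $\Gamma(B)$ are the unlabeled clusters. This graph does not depend on
the coefficients, and two clusters are adjacent exactly when they share $n-1$
variables \cite[Section 5]{Nak21}. The groupoid $\calG(B)$ is generated by mutations
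and permutations. We always impose the involutivity of mutations, the multiplication
law of $S_n$, and the rule $\mu_{\sigma(k)}\sigma=\sigma\mu_k$. Every further relation
is then a closed walk in $\Gamma(B)$.

\begin{defn}
A family of closed walks \emph{suffices} if $\Gamma(B)$ becomes simply connected when
discs are attached along them. A closed walk has \emph{rank at most $r$} if its
clusters have at least $n-r$ variables in common.
\end{defn}

Let us collect the known results that we need. The $c$-vectors $c_k$ and the $G$-cones
are taken with respect to a fixed initial seed with exchange matrix $B$.

\begin{thm}
\label{thm:known}
The following statements hold.
\par
(1). (Sign-coherence, \cite{GHKK18,NZ12}.) Each $c_k$ is nonzero. Its entries are all
nonnegative ($k$ is \emph{green}, $\varepsilon_k=1$) or all nonpositive ($k$ is
\emph{red}, $\varepsilon_k=-1$). The mutation at $k$ acts by
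\begin{align}
\label{eq:cmut}
c_k\mapsto -c_k,\qquad c_j\mapsto c_j+[\varepsilon_kb_{kj}]_+c_k\quad(j\neq k),
\end{align}
where $b_{kj}$ is the current entry. If $B$ is skew-symmetric, the current $(i,j)$ entry
equals $c_i^TBc_j$.
\par
(2). (Connectedness, \cite{CL20}.) Two clusters containing a set $U$ of variables are
connected by mutations that keep every member of $U$.
\par
(3). (Bongartz completion, \cite{CGY23}.) If $U$ is a subset of a cluster, exactly one
cluster contains $U$ and is green in all the remaining directions. In particular, only
the initial cluster is green in all directions.
\par
(4). (Projection, \cite{GHKK18,Mul16,CL20}.) The $G$-cones form a simplicial fan
isomorphic to the cluster complex. The coordinate projection $\bbR^n\to\bbR^I$ maps each
$G$-cone of $B$ into a $G$-cone of $B|_I$.
\par
(5). (Extension, \cite[Theorem 4.3]{Nak11}, \cite[Section 2.4]{KN11}.) A period of $B|_I$
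is a period of $B$. In particular, it returns $B$ up to a permutation.
\end{thm}

\section{Sufficient and insufficient relations}
\label{sec:relations}

\subsection{Inheritance of relations}
We first observe that a relation needed by a submatrix is needed by the whole matrix.

\begin{lem}
\label{lem:retract}
There is a map $\rho$ from the clusters of $B$ to the clusters of $B|_I$ with the following
properties.
\par
(1). It is the identity on the clusters obtained by mutations in $I$.
\par
(2). If some clusters have $n-r$ variables in common, their images have at least $|I|-r$
variables in common.
\par
\noindent
In particular, $\rho$ is a retraction of $\Gamma(B)$ onto $\Gamma(B|_I)$ which sends each edge to
an edge or a vertex.
\end{lem}

\begin{proof}
The projection of a $G$-cone has full dimension. By Theorem \ref{thm:known} (4) it lies in a
unique maximal $G$-cone of $B|_I$, and this defines $\rho$. After mutations in $I$, the
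$I\times I$ block of the $G$-matrix is the $G$-matrix for $B|_I$, and the columns outside $I$ are
still unit vectors. This gives (1). A common face of dimension $n-r$ projects onto a cone of
dimension at least $|I|-r$. That cone lies in the intersection of the image cones, which is a face
of each of them. This gives (2).
\end{proof}

Let $Q_g$ be the quiver of a triangulation of a closed surface of genus $g\geq1$ with two punctures.
It has $6g$ vertices. The next statement combines Lemma \ref{lem:retract} with the example in
\cite[Remark 9.19]{FST08}.

\begin{prop}
\label{prop:surface}
If $Q_g$ is a full subquiver of a quiver mutation equivalent to $B$, then the periods of rank less
than $6g$ do not suffice for $\calG(B)$.
\end{prop}

\begin{proof}
We may assume that $Q_g=B|_I$. The cluster complex $\Delta$ of $Q_g$ is the tagged arc complex
\cite[Section 7]{FST08}. Count a plain end as $1$ and a notched end as $-1$. Adding the ends at each
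puncture, we assign to every tagged arc one of the vectors $(\pm2,0)$, $(0,\pm2)$, $(\pm1,\pm1)$.

Consider a tagged triangulation. If only one tag occurs at each puncture, its vectors lie in one closed
quadrant. If both tags occur at one puncture, then every arc ends at the other puncture, always with the
same tag, and the vectors lie in an open half-plane. So linear extension gives a map
$\Delta\to\bbR^2\setminus\{0\}$.

A closed walk in $\Gamma(Q_g)$ defines a loop in $\Delta$ through barycenters, and hence has a winding
number. This number is zero if the clusters share a variable, because the loop then stays in the star of a
vertex. Choose disjoint nonseparating loops $\alpha,\beta$ based at the two punctures, with notched versions
$\alpha',\beta'$. The cycle $\alpha,\beta,\alpha',\beta'$ of $\Delta$ has winding number $\pm1$. By
Theorem \ref{thm:known} (2), it is homotopic to a closed walk that passes in turn through the clusters
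containing each of these four arcs.

By Lemma \ref{lem:retract}, composing the winding number with $\rho$ gives a nonzero homomorphism
$H_1(\Gamma(B))\to\bbZ$ that vanishes on all closed walks of rank less than $6g$.
\end{proof}

\subsection{Commutation relations}

\begin{proof}[Proof of Theorem \ref{thm:squares}]
Suppose that $1\leq|b_{ij}b_{ji}|\leq3$ at some seed. By Lemma \ref{lem:retract}, $\Gamma(B)$ retracts onto a
cycle of length at least $5$. The image of a square has length at most $4$, so it is contractible. Thus the
squares do not suffice.

Now suppose that no such pair occurs. Work without coefficients, and set all initial variables equal to $1$. By
the Laurent phenomenon \cite{FZ02}, each cluster variable $x$ takes a positive integer value $\bar x$. Given a
closed walk, list the variables occurring on it in an order in which $\bar x$ is nondecreasing. Define the height
of a cluster as the sum of the positions of its variables in this list. Adjacent clusters have different heights.

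Let $t$ be a highest cluster on the walk, and let its two neighbors on the walk lie in the directions $i$ and $j$.
If $i=j$, we delete the backtracking. If $i\neq j$, then $\bar x_i'\leq\bar x_i$ and $\bar x_j'\leq \bar x_j$, and the
exchange relations give
\begin{align}
\bar x_i^2\geq\bar x_i\bar x_i'>\bar x_j^{|b_{ji}|},\qquad
\bar x_j^2\geq\bar x_j\bar x_j'>\bar x_i^{|b_{ij}|}.
\end{align}
If $b_{ij}\neq0$, it follows that $\bar x_i^4>\bar x_i^{|b_{ij}b_{ji}|}\geq\bar x_i^4$, which is absurd. So $b_{ij}=0$,
and a square lets us replace $t$ with $\mu_i\mu_j(t)$. This cluster is lower than $t$ and contains no new variable. Each
step decreases the sum of the heights along the walk, so we eventually reach a constant walk.
\end{proof}

\section{Combination theorem}
\label{sec:sandwich}

From now on all matrices are skew-symmetric, and an integer $\theta\geq4$ is fixed.

\begin{defn}
An entry $b$ is \emph{small} if $0<|b|<\theta$. A sequence of mutations is \emph{bad} for a quiver $Q$ if it leads
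from $Q$ to a quiver with a small entry. A bad sequence for $Q$ is \emph{minimal} if no shorter sequence is bad for
$Q$. The quiver $Q$ is \emph{thick} if it has no bad sequence.
\end{defn}

Thickness is preserved by mutations and by passing to full subquivers. A final segment of a minimal sequence is minimal
for the quiver at which it starts. We write $|c|$ for the sum of the absolute values of the entries of a vector $c$.

\begin{lem}
\label{lem:greenred}
If $k$ is green and $l$ is red at some seed, then $b_{kl}\leq\max(|c_k|,|c_l|)$ at this seed.
\end{lem}

\begin{proof}
We may assume that $b:=b_{kl}\geq2$. By Theorem \ref{thm:known} (2) and (3), mutations in the two directions $k,l$ lead
to a seed where both are green. At that seed let $\alpha$ be the $c$-vector at the tail of the arrows between them, and let
$\beta$ be the one at the head. We compute the other seeds on this line by \eqref{eq:cmut}.

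Mutating the head gives $(\alpha,-\beta)$, with arrows from red to green. The next step gives $(-\alpha,-\beta)$. At every
remaining seed, on either side, the two $c$-vectors are $p_{m-1}$ and $p_m$ up to sign, for some $m\geq1$. Here
\begin{align}
(p_0,p_1)=(\alpha,\beta+b\alpha)\ \text{ or }\ (\beta,\alpha+b\beta),\qquad p_{m+1}=bp_m-p_{m-1}.
\end{align}
Since $b\geq2$, the vectors $p_m$ increase entrywise. Hence $|p_m|\geq b$ for $m\geq1$.
\end{proof}

\begin{defn}
A \emph{sandwich} in a quiver $Q$ is a partition $(X,A,Y)$ of its vertices, with $A\neq\emptyset$, such that for all $x\in X$
and $y\in Y$ we have
\begin{align}
p_x:=\min_{i\in A}b_{xi}\geq\theta,\qquad q_y:=\min_{i\in A}b_{iy}\geq\theta,\qquad b_{yx}\leq\tfrac12p_xq_y.
\end{align}
The sets $X$ and $Y$ may be empty.
\end{defn}

\begin{thm}[Combination]
\label{thm:sandwich}
Let $(X,A,Y)$ be a sandwich in $Q$ such that $Q|_X$, $Q|_A$, and $Q|_Y$ are thick. Then no minimal sequence for $Q$ starts in $A$.
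\end{thm}

Let us state a consequence first, since it enters the induction.

\begin{cor}
\label{cor:triangular}
Suppose that the vertices of $Q$ are divided into two sets $A,Y$, with $b_{iy}\geq\theta$ for all $i\in A$ and $y\in Y$. If $Q|_A$
and $Q|_Y$ are thick, then so is $Q$.
\end{cor}

\begin{proof}
We may assume that both sets are nonempty. The quiver $Q$ has no small entry, and both $(\emptyset,A,Y)$ and $(A,Y,\emptyset)$ are
sandwiches.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sandwich}]
We use induction on the number of vertices and, for a fixed number, on the length of the sequence. Thus Corollary \ref{cor:triangular}
is available for smaller quivers.

Suppose that a minimal sequence starts in $A$. Let $Q'=(b'_{ij})$ be the quiver reached by its longest initial segment inside $A$. Let
$c_k\in\bbZ^A$ be the $c$-vectors of $Q|_A$ at the end of this segment, and let $\bar c_k$ be those of the opposite quiver. Colors refer
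to the vectors $c_k$.

\emph{Step 1.} Some vertex of $A$ is red. Otherwise the segment is a period of $Q|_A$ by Theorem \ref{thm:known} (3). Then $Q'$ is
isomorphic to $Q$ by Theorem \ref{thm:known} (5), which contradicts minimality.

\emph{Step 2.} For $x\in X$ and $y\in Y$, put $\bfp=(b_{xi})_{i\in A}$ and $\bfq=(b_{iy})_{i\in A}$. In $Q|_{A\cup\{y\}}$ the $c$-vector
of $y$ has the form $(\gamma_y,1)$, and $\gamma_y\geq0$ by sign-coherence. Comparing \eqref{eq:mut} with \eqref{eq:cmut} along the segment, we
obtain
\begin{align}
\label{eq:rows}
b'_{xk}=\bfp\cdot c_k,\qquad b'_{ky}=\bfq\cdot\bar c_k,\qquad b'_{xy}=b_{xy}+\bfp\cdot\gamma_y.
\end{align}
All vertices of $X$ lie on the same side of each mutated vertex, so $Q'|_X=Q|_X$. Similarly $Q'|_Y=Q|_Y$.

We claim that
\begin{align}
\label{eq:gamma}
|\gamma_y|\geq q_y.
\end{align}
A mutation at $k$ adds $[\varepsilon_k\,\bfq\cdot\bar c_k]_+c_k$ to $\gamma_y$, where the vectors are the current ones. Since $\bar c_k$ is
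sign-coherent, this is linear in $\bfq$ for $\bfq\geq0$. So $\gamma_y=\Phi\bfq$ for an integer matrix $\Phi$ that does not depend on $\bfq$.
Sign-coherence for the unit vectors $\bfq$ shows that $\Phi$ has nonnegative entries. It is therefore enough to check that $\gamma_y\neq0$. If
$\gamma_y=0$ and $l$ is red, Theorem \ref{thm:known} (1) gives $b'_{yl}=-\bfq\cdot c_l\geq\theta|c_l|$. This contradicts
Lemma \ref{lem:greenred}, and \eqref{eq:gamma} follows. Consequently
\begin{align}
\label{eq:xy}
b'_{xy}\geq p_x|\gamma_y|-\tfrac12p_xq_y\geq\tfrac12\theta|\gamma_y|\geq\theta.
\end{align}

\emph{Step 3.} By \eqref{eq:rows} and \eqref{eq:xy}, $Q'$ has no small entry. So the sequence continues, with a vertex of $X$ or of $Y$. Reversing
all arrows if necessary, we may assume that it continues in $X$. Let $X'$ be the set of red vertices of $A$, and let $Y'$ consist of $Y$ and the
green vertices of $A$.

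We show that $(X',X,Y')$ is a sandwich in $Q'$. For $l$ red, $k$ green, and $y\in Y$, the new minima satisfy
\begin{align}
p'_l\geq\theta|c_l|,\qquad q'_k\geq\theta|c_k|,\qquad q'_y\geq\tfrac12\theta|\gamma_y|\geq\theta.
\end{align}
Lemma \ref{lem:greenred} gives $b'_{kl}\leq|c_k||c_l|\leq\frac12p'_lq'_k$. Applied to $Q|_{A\cup\{y\}}$, it also gives
$b'_{yl}\leq2|\gamma_y||c_l|\leq\frac12p'_lq'_y$. This is the required condition.

The quivers $Q'|_{X'}$ and $Q'|_X$ are thick. Since $X\neq\emptyset$, the quiver $Q|_{A\cup Y}$ is smaller than $Q$, so it is thick by
Corollary \ref{cor:triangular}. Hence $Q'|_{Y'}$ is thick too. The rest of the sequence is minimal for $Q'$ and starts in $X$, which contradicts the
induction hypothesis.
\end{proof}

\section{Forks with a marked vertex}
\label{sec:forks}

Theorem \ref{thm:sandwich} requires each outside vertex to be joined to all of $A$ in one direction. Here we treat a situation in which one vertex
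violates this requirement.

A set of vertices is \emph{independent} if it carries no arrows. Mutations in an independent set $P$ commute and keep $P$ independent. So an initial
segment of a minimal sequence that stays in $P$ repeats no vertex. For $S\subset P$ we write $\mu_S$ for the product of the mutations in $S$.

\subsection{Forks}
The following is a version of the forks of \cite{War14} in which the point of return is replaced with an independent set; compare the pre-forks of
\cite{Erv23}. We write $I\Rightarrow I'$ if $b_{ij}\geq\theta$ for all $i\in I$ and $j\in I'$.

\begin{defn}
A \emph{chain} is a quiver divided into independent \emph{parts} $P_1,P_2,\dots$ such that $P_i\Rightarrow P_j$ for $i<j$. A \emph{fork} is a quiver
divided into possibly empty sets $L,R,D^-,D^+$ with the following properties.
\par
(a). $L$ and $R$ are chains, $L\Rightarrow R$, and $D:=D^-\cup D^+$ is independent.
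\par
(b). $R\Rightarrow D^-\Rightarrow L\Rightarrow D^+\Rightarrow R$.
\par
(c). $b_{xy}\geq\max(b_{dx},b_{yd})$ for $x\in L$, $y\in R$, and $d\in D^-$.
\end{defn}

Reversing all arrows and exchanging $L$ with $R$ gives a fork again. By this symmetry it will be enough to consider mutations in $L$.

\begin{lem}
\label{lem:fork}
Let $S$ be a nonempty subset of a part $P$ of $L$. Then $\mu_S$ produces a fork with $D^-$ and $D^+$ replaced with $S$ and $P\setminus S$, and with
\begin{align*}
L'&=D^-\cup(\text{the parts of $L$ before $P$}),\\
R'&=(\text{the parts of $L$ after $P$})\cup D^+\cup R.
\end{align*}
Consequently, no minimal sequence for a fork starts outside $D$. In particular, every chain is thick.
\end{lem}

\begin{proof}
We have $L'\Rightarrow P\Rightarrow R'$. So the arrows inside $L'$ and inside $R'$ do not change, and both sets are chains in the order displayed. Let
$x\in L'$, $y\in R'$, and $k\in S$. Either $b_{xy}\geq0$, or $x\in D^-$ and $y\in R$. In the second case $b_{xy}\geq-b_{ky}$ by (c). In both cases
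\begin{align}
b'_{xy}\geq(b_{xk}-1)b_{ky}\geq\max(b_{xk},b_{ky}),
\end{align}
which proves the first assertion.

A fork has no small entry. If a minimal sequence starts in a part $P$, its longest initial segment in $P$ leads to a new fork, and the rest is a shorter
minimal sequence starting outside the new set $D$. The second assertion follows by induction on the length. A chain is a fork with $D=\emptyset$.
\end{proof}

\subsection{Adding a marked vertex}
Now consider a quiver with a distinguished vertex $u$, and put $a_k=b_{uk}$. The quiver obtained by deleting $u$ is called the \emph{core}. An arrow $k\to l$
of the core is \emph{critical} if $a_k>0>a_l$, that is, if it forms an oriented triangle with $u$. For a critical arrow we consider the inequalities
\begin{align*}
(*_u)\quad b_{kl}\leq\tfrac12|a_ka_l|,\qquad
(*_k)\quad |a_l|\leq\tfrac12b_{kl}|a_k|,\qquad
(*_l)\quad |a_k|\leq\tfrac12b_{kl}|a_l|.
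\end{align*}

\begin{lem}
\label{lem:atu}
Suppose that the core is thick, that $|a_k|\geq\theta$ for every vertex $k$ of the core, and that every critical arrow satisfies $(*_u)$. Then no minimal
sequence starts at $u$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:sandwich} to $X=\{a<0\}$, $A=\{u\}$, and $Y=\{a>0\}$.
\end{proof}

\begin{defn}
A \emph{marked fork} is a quiver whose core is a thick fork, such that $|a_k|\geq\theta$ on the core and every critical arrow satisfies all three inequalities,
with two possible exceptions.
\par
(i). If $a>0$ on $R$, then $(*_d)$ may fail for arrows from $R$ to $d\in D^-$.
\par
(ii). If $a<0$ on $L$, then $(*_d)$ may fail for arrows from $d\in D^-$ to $L$.
\end{defn}

\begin{prop}
\label{prop:marked}
No minimal sequence for a marked fork starts outside $D$.
\end{prop}

\begin{proof}
A start at $u$ is excluded by Lemma \ref{lem:atu}. As in Lemma \ref{lem:fork}, it remains to show that $\mu_S$ produces a marked fork when $S$ is a nonempty
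subset of a part $P$ of $L$. Let $S^+$ and $S^-$ be the subsets of $S$ on which $a$ is positive and negative, respectively. For $y\in R'$ and $x\in L'$ we have
\begin{align}
a'_y=a_y+\sum_{k\in S^+}a_kb_{ky},\qquad a'_x=a_x-\sum_{k\in S^-}|a_k|b_{xk}.
\end{align}
The inequalities $(*_k)$ hold for $k\in P$, because $P$ is disjoint from $D^-$. Therefore
\begin{align}
\label{eq:dominant}
a'_y\geq\tfrac12a_kb_{ky}\quad(k\in S^+),\qquad a'_x\leq-\tfrac12|a_k|b_{xk}\quad(k\in S^-).
\end{align}
In particular, all new entries have absolute value at least $\theta$.

Consider a new critical arrow with an endpoint in $S$. If it is $y\to k$ with $y\in R'$, then $k\in S^+$. By \eqref{eq:dominant}, $a'>0$ on $R'$, and $(*_u)$
and $(*_y)$ hold. So this arrow is allowed by (i). In the same way, an arrow $k\to x$ with $x\in L'$ is allowed by (ii).

Next consider a new critical arrow $i\to j$ with no endpoint in $S$. Suppose first that $S^+\neq\emptyset$. Then $j\notin R'$, so $i\in L'$. Since $a'_i>0$, we have
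$S^-=\emptyset$. Thus $b_{ij}$, $a_i$, and $a_j$ are unchanged. This old critical arrow was not of type (i), since $i\notin R$. It was not of type (ii), since $a>0$
on $S^+\subset L$. So it satisfies all three inequalities.

Suppose finally that $S^+=\emptyset$. Then $i\notin L'$, so both endpoints lie in $R'\cup(P\setminus S)$. Again the three numbers are unchanged. Neither endpoint belongs
to $D^-$, so all three inequalities hold.
\end{proof}

\part{Undecidability}
\label{part:two}

\section{A linear orbit problem}
\label{sec:linear}

Let $(h_{ij})_{i,j=0}^m$ be a symmetric integer matrix. For $1\leq i\leq m$, define an involution $\tau_i$ of $\bbZ^{m+1}$ by
\begin{align}
\label{eq:tau}
(\tau_i\lambda)_i=-\lambda_i,\qquad(\tau_i\lambda)_j=\lambda_j+h_{ij}\lambda_i\quad(j\neq i).
\end{align}
There is no involution for the index $0$, which will serve as the output.

\begin{thm}
\label{thm:linear}
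For every finitely presented group $G$ there are a symmetric matrix $(h_{ij})_{i,j=0}^m$ with even entries, a constant $K$, and a computable map from words $w$ in the generators
of $G$ to vectors $\lambda(w)\in\bbZ^{m+1}$, such that the orbit $\calO(w)$ of $\lambda(w)$ under $\tau_1,\dots,\tau_m$ has the following properties.
\par
(1). $0<|\lambda_i|\leq K|\lambda_j|$ for all $\lambda\in\calO(w)$ and all $i,j$.
\par
(2). If $w=1$ in $G$, then $\lambda_0=18$ for some $\lambda\in\calO(w)$.
\par
(3). If $w\neq1$ in $G$, then $|\lambda_0|\geq36$ for all $\lambda\in\calO(w)$.
\end{thm}

\begin{proof}
\emph{Step 1. A subgroup generated by involutions.}
Let $G=\langle y_1,\dots,y_d\mid\calR\rangle$. Let $F$ be the free product of groups of order two with generators $f_1,\dots,f_{2d+1}$, and substitute $y_j=f_{2j-1}f_{2j}$. The quotient
of $F$ by $\calR$ is $G'*\langle f_{2d+1}\rangle$. Here $G'$ is obtained from $G$ by amalgamating dihedral groups along the cyclic groups $\langle y_j\rangle$, so $G$ embeds in $G'$.

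Following the idea of \cite{Mih58}, let $\calM\subset F\times F$ be generated by the pairs
\begin{align}
(f_j,f_j),\qquad(zf_jz^{-1},f_j)\qquad(1\leq j\leq2d+1,\ z\in\calR).
\end{align}
Enumerate these pairs as $(\alpha_i,\alpha_i')$. The group $\calM$ consists of the pairs whose entries have the same image in the quotient $\Pi$ of $F$ obtained by making every $z\in\calR$
central. Put $\gamma=[w,f_{2d+1}]$. If $w=1$ in $G$, then $w$ is central in $\Pi$, so $\gamma=1$ in $\Pi$. If $w\neq1$ in $G$, then $\gamma\neq1$ already in the quotient
$G'*\langle f_{2d+1}\rangle$ of $\Pi$. Hence
\begin{align}
\label{eq:member}
(\gamma,1)\in\calM\quad\Longleftrightarrow\quad w=1\text{ in }G.
\end{align}

\emph{Step 2. An action on matrices.}
Put $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Represent $f_j$, up to sign, by $U^{18j}JU^{-18j}$. It acts on the
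ratio $\zeta=p_1/p_2$ of a vector $p$ by $\zeta\mapsto18j-1/(\zeta-18j)$. By induction on the length, a reduced word beginning with $f_j$ sends $e_1$ to a vector with
\begin{align}
\label{eq:ratio}
|\zeta-18j|\leq1/17.
\end{align}
Thus $p\in\pm Fe_1$ always satisfies $|p_1|\geq|p_2|$, and $|p_1|\geq17$ unless the word is empty.

Each $\alpha_i$ is conjugate in $F$ to some $f_j$, and all $f_j$ are congruent to $\pm J$ modulo $18$. So we can write $\alpha_i=\pm g_iJg_i^{-1}$, where $g_i\equiv I\pmod{18}$ has the form
$\phi U^{18j}J^k$ with $\phi$ a lift of an element of $F$. Choose $g_i'$ for $\alpha_i'$ in the same way.

On $2\times2$ matrices use the symmetric bilinear form
\begin{align}
(X,Y)=\det(X+Y)-\det X-\det Y,
\end{align}
and put $E_i=g_i(g_i')^T$ and $E_i'=g_iJ(g_i')^T$. The identity $JYJ=Y-(Y,I)I-(Y,J)J$ shows that
\begin{align}
\label{eq:sigma}
\sigma_i(X):=X-(X,E_i)E_i-(X,E_i')E_i'=\pm\alpha_iX(\alpha_i')^T.
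\end{align}
Let $\calX$ be the orbit of $\gamma e_1e_1^T$ under the maps $\sigma_i$. The commutator $\gamma$ is a well-defined matrix, congruent to $I$ modulo $18$. Up to sign, $\calX$ consists of the matrices
\begin{align}
X=pq^T,\qquad p=\phi\gamma e_1,\quad q=\phi'e_1,\quad(\phi,\phi')\in\calM.
\end{align}
By \eqref{eq:member} and \eqref{eq:ratio}, if $w\neq1$, then $|X_{11}|\geq17$ on $\calX$. If $w=1$, then $X_{11}=\pm1$ for some $X\in\calX$. The sign is positive: modulo $18$ each $\sigma_i$ is
$X\mapsto JXJ$, so $X_{11}\equiv0$ or $1$ throughout $\calX$.

\emph{Step 3. Splitting each $\sigma_i$ into three involutions.}
The vectors
\begin{align}
t=(1,2,2),\qquad\xi=(2,1,-2),\qquad\xi'=(2,-2,1)
\end{align}
are pairwise orthogonal and have length $3$. Our indices $1,\dots,m$ are the pairs $(i,k)$ with $k=1,2,3$. We refer to the three indices with a given $i$ as the $i$th \emph{triple}. Put
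\begin{align}
\beta_{ik}=\xi_kE_i+\xi_k'E_i',\qquad\beta_0=18e_2e_2^T.
\end{align}
To $X\in\calX$ we attach the \emph{regular} vector with coordinates $\lambda_{ik}=(X,\beta_{ik})$ and $\lambda_0=(X,\beta_0)=18X_{11}$. Let $\lambda(w)$ be the one attached to $\gamma e_1e_1^T$. For regular vectors
we have
\begin{align}
\label{eq:frame}
\sum_kt_k\lambda_{ik}=0,\qquad\frac19\sum_k\lambda_{ik}\beta_{ik}=X-\sigma_i(X).
\end{align}

We claim that all coordinates of a regular vector are comparable. For $X=pq^T$ put $\tilde p=g_i^{-1}p$ and $\tilde q=(g_i')^{-1}q$. By \eqref{eq:ratio}, each of these vectors makes an angle of less than $4^\circ$ with a
coordinate axis. The numbers $(X,E_i)$ and $\pm(X,E_i')$ are the scalar product and the determinant of $\tilde p$ and $\tilde q$. After division by the product of the Euclidean lengths of $\tilde p$ and $\tilde q$, one of
them has absolute value at least $0.99$ and the other at most $0.14$. Since $|\xi_k|,|\xi_k'|\in\{1,2\}$, the number $|\lambda_{ik}|$ lies between two positive constant multiples of the product of the lengths of $p$ and $q$. So
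does $|\lambda_0|=18|p_1q_1|$. Writing $\|\lambda\|$ for the maximum norm, we obtain a constant $K_0\geq3$, independent of $w$, such that every coordinate of a regular vector has absolute value at least $\|\lambda\|/K_0>0$.

Take a large multiple $P$ of $18$. Set $h=0$ inside each triple and at $(0,0)$, and set
\begin{align}
h_{ik,jl}&=\tfrac19\bigl((P-2)t_kt_l-(\beta_{ik},\beta_{jl})\bigr)\quad(i\neq j),\\
h_{ik,0}=h_{0,ik}&=\tfrac19\bigl(Pt_k-(\beta_{ik},\beta_0)\bigr).
\end{align}
These are even integers, because $E_i\equiv I$ and $E_i'\equiv J$ modulo $18$, and hence
\begin{align}
(\beta_{ik},\beta_{jl})\equiv2(\xi_k\xi_l+\xi_k'\xi_l')=18\delta_{kl}-2t_kt_l\pmod{18}.
\end{align}
The three involutions \eqref{eq:tau} of the $i$th triple commute. By \eqref{eq:frame}, their product sends the regular vector of $X$ to that of $\sigma_i(X)$. This proves (2). It also proves (1) and (3) for regular vectors.

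\emph{Step 4. The other vectors of the orbit.}
Call an integer vector \emph{$i$-dominant} if its coordinates outside the $i$th triple have a common sign, are within a factor $3$ of each other, and exceed those inside the triple in absolute value. Apply the involutions in a nonempty
subset $S$ of the $j$th triple to a vector $\lambda$, in one of two situations:
\begin{itemize}
\item $\lambda$ is regular, and $S$ is not the whole triple;
\item $\lambda$ is $i$-dominant for some $i\neq j$.
\end{itemize}
Put $\omega=\sum_{k\in S}t_k\lambda_{jk}$. In the first situation, \eqref{eq:frame} shows that $\omega=\pm t_k\lambda_{jk}$ for some $k$. In the second, all terms of $\omega$ have the same sign. In both situations
\begin{align}
\|\lambda\|/K_0\leq|\omega|\leq5\|\lambda\|,\qquad|\lambda_{jk}|\geq\|\lambda\|/K_0\quad(k=1,2,3).
\end{align}
Each coordinate outside the $j$th triple becomes $\frac19Pt'\omega+O(\|\lambda\|)$ with $t'\in\{1,2\}$, where the implied constant does not depend on $P$. So, for large $P$, the result is $j$-dominant, satisfies (1) with $K=2K_0P$, and
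has $|\lambda_0|\geq36$. Every vector of $\calO(w)$ is regular or is obtained from a regular vector by a succession of such steps. This completes the proof.
\end{proof}

\section{Simulation by mutations}
\label{sec:simulation}

In this section we prove Theorem \ref{thm:dichotomy}. Fix $Q_0$, $\theta$, $G$, and the data of Theorem \ref{thm:linear}.

\subsection{Blocks}
A \emph{block} is a set of eight vertices $k$, carrying signs $\eta_k,\rho_k$ and odd integers $s_k=1001+e_k$. There are two vertices for each pair of signs:
\begin{align*}
\begin{array}{c|cccc}
(\eta_k,\rho_k)&(+,+)&(+,-)&(-,+)&(-,-)\\ \hline
e_k&\pm2&\pm16&\pm8&\pm14
\end{array}
\end{align*}
We also allow the block obtained by reversing all eight signs $\eta_k$. For a subset $S$ of a block, put
\begin{align}
\iota(S)=\sum_{k\in S}\eta_ks_k^2,\qquad\kappa_\pm(S)=\sum_{k\in S,\ \eta_k\rho_k=\pm1}\eta_ks_k.
\end{align}

\begin{lem}
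\label{lem:block}
The following statements hold.
\par
(1). Summed over the whole block, each of $\eta_ks_k^2$, $\eta_ks_k\rho_k$, and $\eta_k\rho_k^2$ gives zero.
\par
(2). $\iota(S)\neq0$ if $S$ is nonempty and proper.
\par
(3). $\kappa_\pm(S)=0$ if and only if $S$ contains all or none of the four vertices with $\eta_k\rho_k=\pm1$.
\par
(4). If $\kappa_+(S)+\kappa_-(S)\neq0$, then this number has the same sign as $\iota(S)$.
\end{lem}

\begin{proof}
Claim (1) follows from $2^2+16^2=8^2+14^2$. Put $n_j=\sum_{k\in S}\eta_ke_k^j$, so that $|n_1|\leq40$ and $|n_2|\leq520$. Then
\begin{align}
\iota=1001^2n_0+2002\,n_1+n_2,\qquad\kappa_++\kappa_-=1001\,n_0+n_1.
\end{align}
Each sum has the sign of its first nonzero term. This proves (4), and shows that $\iota=0$ forces $n_0=n_1=n_2=0$. The equation $n_2=0$ holds only if $S$ is empty, is the whole block, or contains one vertex from each column of the table. In
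the last case $n_1=\pm2\pm16\pm8\pm14\neq0$. This proves (2). If $\kappa_\pm=0$, then $S$ contains equally many vertices from the two columns concerned. It cannot contain exactly one from each, since $\pm2\pm14$ and $\pm16\pm8$ are nonzero. This
proves (3).
\end{proof}

\subsection{The quivers}
Let $V_1$ and $V_2$ be the sets of vertices and of arrows of $Q_0$, respectively. Replacing each arrow $e\colon i\to j$ with $i\to e\to j$ gives a bipartite quiver on $V_1\sqcup V_2$. Denote its entries by $\delta_{vv'}\in\{0,\pm1\}$, where
$v\in V_1$ and $v'\in V_2$. Mutating it at all vertices of $V_2$ produces $Q_0$ on $V_1$.

Our vertex set is
\begin{align}
\{u\}\sqcup D_0\sqcup D_1\sqcup\dots\sqcup D_m,\qquad D_0=V_1\sqcup V_2,
\end{align}
where $D_1,\dots,D_m$ are blocks. On $D_0$ we put $\eta=s=1$, with $\rho=1$ on $V_1$ and $\rho=-1$ on $V_2$.

Let $N$ be a large integer, and put $M=N^2$. For $i\neq j$, choose $N_{ij}=N_{ji}\in\{N,N+1\}$ with the parity of $h_{ij}/2$. For $k\in D_i$ and $l\in D_j$, the number
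\begin{align}
\label{eq:weight}
w_{kl}=\tfrac12N_{ij}s_ks_l+\tfrac14h_{ij}\rho_k\rho_l
\end{align}
is an integer, and it is at least $N/3$. In what follows the implied constants depend only on $(h_{ij})$ and $K$, and $N$ is large compared with these and with $\theta$.

\begin{defn}
For $\lambda\in\calO(w)$, a \emph{standard quiver of type $\lambda$} has the entries
\begin{alignat}{2}
b_{kl}&=\eta_k\eta_lw_{kl}&\qquad&(k\in D_i,\ l\in D_j,\ i<j),\\
b_{vv'}&=(18M)^2+\delta_{vv'}&&(v\in V_1,\ v'\in V_2),\\
a_k=b_{uk}&=M\rho_k\lambda_i&&(k\in D_i).
\end{alignat}
The sets $V_1,V_2,D_1,\dots,D_m$ are independent. Each block may carry either system of signs $\eta$. We let $Q(w)$ be the standard quiver of type $\lambda(w)$ with the signs given in the table.
\end{defn}

Only the arrows at $u$ depend on $w$.

Fix a standard quiver and an index $i\geq1$. The rest of the core splits into two \emph{sides} $Z^+$ and $Z^-$ of the block $D_i$. A vertex $k\in D_i$ satisfies $Z^-\Rightarrow\{k\}\Rightarrow Z^+$ if $\eta_k=1$, and the opposite relations if
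$\eta_k=-1$. Explicitly, $Z^\pm$ consists of the vertices with $\eta=\pm1$ in $D_{i+1},\dots,D_m$, followed by those with $\eta=\mp1$ in $D_0,\dots,D_{i-1}$. In this order, with $V_1$ before $V_2$, each side is a chain. Note that $D_0\subset Z^-$.

Let $S\subset D_i$. By \eqref{eq:mut}, $\mu_S$ does not change the arrows inside either side. For $x\in Z^-$, $y\in Z^+$, and $l\in Z^\pm$, it gives
\begin{align}
\label{eq:cross}
b'_{xy}&=b_{xy}+\sum_{k\in S}\eta_kw_{kx}w_{ky},\\
\label{eq:row}
a'_l&=a_l+\sum_{k\in S,\ \pm\eta_ka_k>0}a_kw_{kl}.
\end{align}

\begin{lem}
\label{lem:step}
The mutation $\mu_{D_i}$ sends a standard quiver of type $\lambda$ to one of type $\tau_i\lambda$.
\end{lem}

\begin{proof}
For $S=D_i$, the sum in \eqref{eq:cross} vanishes by Lemma \ref{lem:block} (1). The sum in \eqref{eq:row} runs over four vertices with a common value of $\eta_k\rho_k$, and on them $\sum\rho_ks_k=0$. By \eqref{eq:weight}, it equals
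$M\rho_lh_{ij}\lambda_i$ for $l\in D_j$. Finally, reversing the arrows at $D_i$ changes the signs $\eta_k$ and the sign of $\lambda_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy} (1)]
If $w=1$, then by Theorem \ref{thm:linear} (2) and Lemma \ref{lem:step} we can reach a standard quiver with $\lambda_0=18$. There $a=18M$ on $V_1$ and $a=-18M$ on $V_2$. The mutation at $u$ turns $b_{vv'}$ into $\delta_{vv'}$ and keeps $V_1$ and $V_2$
independent. Mutating the vertices of $V_2$ then produces $Q_0$.
\end{proof}

\subsection{Incomplete steps}
For the rest of this section we assume that $w\neq1$. We describe the quiver obtained from a standard quiver of type $\lambda$ by $\mu_S$, for an arbitrary $S\subset D_i$.

Put $\bar a=M|\lambda_i|$. Let $\kappa^+$ be the one of $\kappa_\pm(S)$ that is taken over the vertices with $\eta_ka_k>0$, and let $\kappa^-$ be the other one. From \eqref{eq:weight}--\eqref{eq:row} and Theorem \ref{thm:linear} (1) we get
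\begin{align}
\label{eq:cross2}
b'_{xy}&=\tfrac14N^2s_xs_y\,\iota(S)+O(N)&&(x\in Z^-,\ y\in Z^+),\\
\label{eq:row2}
a'_l&=\pm\bar a\bigl(\tfrac12Ns_l\kappa^\pm+O(1)\bigr)&&(l\in Z^\pm).
\end{align}
Call the side $Z^\pm$ \emph{uniform} if $\kappa^\pm\neq0$, and \emph{plain} otherwise. On a uniform side, $a'$ has the constant sign $\pm\operatorname{sgn}\kappa^\pm$, and $|a'|\geq N\bar a/3$. On a plain side, Lemma \ref{lem:block} (3) and the proof
of Lemma \ref{lem:step} show that $a'$ agrees with the row of a standard quiver of type $\lambda$ or $\tau_i\lambda$.

\begin{lem}
\label{lem:incomplete}
The quiver obtained by $\mu_S$ has the following properties.
\par
(1). If $S$ is nonempty and proper, its core is a fork with $D=D_i$. We have $(L,R)=(Z^-,Z^+)$ if $\iota(S)>0$, and $(L,R)=(Z^+,Z^-)$ if $\iota(S)<0$.
\par
(2). Every critical arrow satisfies $(*_u)$.
\par
(3). A critical arrow with no endpoint in a uniform side satisfies all three inequalities.
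\par
(4). A critical arrow between $D_i$ and a vertex $l$ of a uniform side satisfies $(*_l)$.
\end{lem}

\begin{proof}
Claim (1) follows from Lemma \ref{lem:block} (2) and \eqref{eq:cross2}, since the entries between $D_i$ and the sides are $O(N)$.

All entries $a'_k$ have absolute value at least $M=N^2$. All entries of the core outside $D_0\times D_0$ are $O(N^2)$. This proves (2) for arrows not inside $D_0$. An arrow from $V_1$ to $V_2$ can be critical only if $Z^-$ is plain. In that case
$|a'|\geq36M$ on $D_0$ by Theorem \ref{thm:linear} (3), and $(18M)^2+1\leq\frac12(36M)^2$.

On $D_i$ and on the plain sides, the values $|a'_k|$ are within a factor $K^2$ of each other. Every nonzero entry of the core has absolute value at least $N/3\geq2K^2$. This proves (3). Claim (4) holds because $|a'_l|\geq\bar a$.
\end{proof}

\subsection{Thickness}

\begin{lem}
\label{lem:core}
The core of a standard quiver is thick.
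\end{lem}

\begin{proof}
Among all bad sequences for all such cores, choose a shortest one. It is not empty.

Suppose that it starts in $D_i$ with $i\geq1$, and let $\mu_S$ be its longest initial segment in $D_i$. If $S=D_i$, Lemma \ref{lem:step} gives a shorter bad sequence for another standard core. So $\mu_S$ leads to a fork with $D=D_i$, and the sequence
continues outside $D$. This contradicts Lemma \ref{lem:fork}.

Suppose that it starts in $A=V_1$ or $A=V_2$. Let $X$ and $Y$ be the sets of vertices with arrows to and from $A$, respectively. They are chains, hence thick. The entries between $X$ and $Y$ are $O(N)$, while $p_x,q_y\geq N/3$. So $(X,A,Y)$ is a
sandwich, and Theorem \ref{thm:sandwich} gives a contradiction.
\end{proof}

\begin{lem}
\label{lem:half}
Let $Z$ be a side of $D_i$ in a standard quiver. The full subquiver on $Z\cup D_i\cup\{u\}$ is thick.
\end{lem}

\begin{proof}
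We claim that, after $\mu_S$ for any $S\subset D_i$, this subquiver is a marked fork with $D=D_i$. Its core is thick by Lemma \ref{lem:core}. We may regard this core as a fork in two ways: with $(L,R)=(Z,\emptyset)$ or with $(L,R)=(\emptyset,Z)$. If $Z$ is
plain, either way will do, by Lemma \ref{lem:incomplete} (3). If $Z$ is uniform, we take $R=Z$ when $a'>0$ on $Z$, and $L=Z$ when $a'<0$ on $Z$. Then every critical arrow is of type (i) or (ii), and Lemma \ref{lem:incomplete} (2) and (4) apply.

A minimal sequence would begin with some $\mu_S$, possibly with $S=\emptyset$, and would then continue outside $D_i$. This contradicts Proposition \ref{prop:marked}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy} (2)]
We show that all standard quivers with type in $\calO(w)$ are thick. Otherwise, choose a shortest bad sequence among all of them. It is not empty, and there are three cases according to its first vertex.

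\emph{Case 1: the sequence starts at $u$.} This is excluded by Lemmas \ref{lem:atu} and \ref{lem:core}, together with Lemma \ref{lem:incomplete} (2) for $S=\emptyset$.

\emph{Case 2: the sequence starts in $A=V_1$ or $A=V_2$.} Add $u$ to the appropriate one of the sets $X,Y$ in the proof of Lemma \ref{lem:core}. The result is still a sandwich, because $a$ is constant on $A$ and the values $|a_k|$ are within a factor
$K\leq N/6$ of each other. The set containing $u$ is a marked fork with $D=\emptyset$, by Lemma \ref{lem:incomplete} (3) for $S=\emptyset$. So it is thick by Proposition \ref{prop:marked}. Now Theorem \ref{thm:sandwich} gives a contradiction.

\emph{Case 3: the sequence starts in $D_i$ with $i\geq1$.} As before, its longest initial segment in $D_i$ is $\mu_S$ for a nonempty proper subset $S$. The resulting quiver $Q'$ has no small entry, so the sequence continues outside $D_i$.

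Suppose first that at most one side is uniform. If $Z^\pm$ is uniform, then $\kappa^\pm$ has the sign of $\iota(S)$ by Lemma \ref{lem:block} (4). By \eqref{eq:row2} and Lemma \ref{lem:incomplete} (1), the uniform side is then either $R$ with $a'>0$, or $L$
with $a'<0$. In both cases every critical arrow that meets this side is of type (i) or (ii). By Lemmas \ref{lem:incomplete} and \ref{lem:core}, $Q'$ is a marked fork with $D=D_i$. This contradicts Proposition \ref{prop:marked}.

Suppose next that both sides are uniform. The sequence cannot continue at $u$, by Lemmas \ref{lem:atu}, \ref{lem:incomplete} (2), and \ref{lem:core}. So it continues in one side $A$. Let $Z$ be the other side. Every vertex outside $A$ is joined to all of $A$ in
one direction, which defines a partition $(X,A,Y)$. The numbers of arrows to or from a vertex of $A$ are at least
\begin{align}
N^2/5\ \text{ for }Z,\qquad N/3\ \text{ for }D_i,\qquad N\bar a/3\ \text{ for }u.
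\end{align}
The set $Z$ lies entirely in $X$ or in $Y$, and $D_i$ is independent. The remaining entries between $X$ and $Y$ are $O(N)$ between $Z$ and $D_i$, are $O(N\bar a)$ between $u$ and $Z$, and are $\pm\bar a$ between $u$ and $D_i$. Hence $(X,A,Y)$ is a sandwich. The
chain $A$ is thick. The quivers on $X$ and $Y$ are full subquivers of $Q'|_{Z\cup D_i\cup\{u\}}$, which is thick by Lemma \ref{lem:half}. Theorem \ref{thm:sandwich} gives the final contradiction.
\end{proof}

\section{Undecidability results}
\label{sec:results}

Let $G$ be a finitely presented group with unsolvable word problem. Such a group exists by the Novikov--Boone theorem \cite[Chapter IV]{LS77}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $g$ with $6g>r$, and apply Theorem \ref{thm:dichotomy} with $Q_0=Q_g$ and $\theta=4$. If $w=1$, then the periods of rank at most $r$ do not suffice for $Q(w)$, by Proposition \ref{prop:surface}. If $w\neq1$, then the squares suffice, by
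Theorem \ref{thm:squares}. An algorithm that distinguished these two cases would solve the word problem of $G$.
\end{proof}

\begin{cor}
\label{cor:fomin}
Let $Q_0$ be any quiver with at least one arrow. There is an integer $n$ such that no algorithm decides whether a given $n$-vertex quiver is mutation equivalent to a quiver containing $Q_0$ as a full subquiver. In particular, for each $k\geq1$ it is undecidable whether a
quiver can be mutated so that some two vertices are joined by exactly $k$ arrows.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:dichotomy} with $\theta\geq4$ larger than all entries of $Q_0$.
\end{proof}

\section{Open problem}
\label{sec:open}

Theorem \ref{thm:main} rules out any solution of Problem \ref{prob:main} from which one could read off the relations that a given $B$ needs. The obstruction is that one cannot know which submatrices occur in the mutation class of $B$. The theorem does not rule out
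a list of relations, indexed by submatrices, that is complete although one cannot tell which of its members apply to $B$. Theorem \ref{thm:squares} gives such a list when no pentagon, hexagon, or octagon occurs.

Let us call an $n\times n$ exchange matrix \emph{primitive} if the periods of rank less than $n$ do not suffice for it. The quivers $Q_g$ are primitive by Proposition \ref{prop:surface}, so there is no finite list that works for all ranks at once. We do not know
the answer to the following question.

\begin{problem}
For each $n$, are there only finitely many mutation classes of primitive $n\times n$ exchange matrices?
\end{problem}

\end{document}
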